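# The Kirchberg–Phillips theorem for actions of unitary tensor categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a unitary tensor category with countably many simple objects. We prove that outer amenable actions of $\mathcal C$ on Kirchberg algebras are classified up to cocycle conjugacy by $KK^{\mathcal C}$. For fusion categories, and more generally for amenable categories, this classifies all outer actions. We deduce a Kirchberg–Phillips theorem for compact quantum groups and classify their generating quasi-free actions on Cuntz algebras.

## 1. Introduction

A Kirchberg algebra is a separable, nuclear, simple, purely infinite C\*-algebra. Kirchberg and Phillips classified these algebras by KK-theory [KP, Ph]. Gabriel [Ga] applied their theorem to the quasi-free action of a compact quantum group $\mathbb G$ on a Cuntz algebra. He showed that, under suitable hypotheses, the fixed point algebra is a Kirchberg algebra that depends only on the fusion rules.

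To classify the actions themselves, one must classify the fixed point algebra together with the action of $\operatorname{Rep}\mathbb G$ on it. The same problem for other tensor categories underlies the classification of finite index inclusions and of anomalous group actions. It is the C\*-counterpart of Popa's classification of amenable subfactors [Po].

**Previous results.** Gabe and Szabó [GS] classified amenable, isometrically shift-absorbing actions of locally compact groups on Kirchberg algebras. Izumi [Iz] identified this class for compact groups, and Gabe [Gb] deduced a classification of quasi-free actions of compact groups.

For tensor categories, Arano, Kitamura and Kubota [AKK] constructed $KK^{\mathcal C}$ with classification in view, and Kitamura [Ki] constructed outer actions on Kirchberg algebras. Girón Pacheco, Kitamura and Neagu proved a stable uniqueness theorem [GKN1]. They also introduced an amenability condition, the amplified quasicentral approximation property (amplified QAP), and constructed outer actions satisfying it [GKN2]. That paper announces further work on outer actions, which I have not seen.

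Classification is known for special classes, such as inductive limit actions of fusion categories on AF-algebras [CHJ] and anomalous Rokhlin actions of finite groups [GPS]. To my knowledge, no classification of outer actions on Kirchberg algebras has appeared, even for fusion categories.

**New results.** Amenability of an action is defined in §2.3. It follows from the amplified QAP, and it is automatic when $\mathcal C$ is amenable. No UCT is assumed.

**Theorem A.** *Let $A$ and $B$ be Kirchberg algebras with outer amenable actions of $\mathcal C$, and let $x\in KK^{\mathcal C}(A,B)$ be invertible.*

1. *If $A,B$ are unital and $x$ maps $[1_A]\in K_0(A)$ to $[1_B]$, then $x$ is induced by a cocycle conjugacy.*
2. *In general, $x$ is induced by an equivariant Morita equivalence. If $A,B$ are stable, it is induced by a cocycle conjugacy.*

This follows from a classification of morphisms in which the action on the target is arbitrary.

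**Theorem B.** *Let $A$ be a unital Kirchberg algebra with an outer amenable action of $\mathcal C$. Let $B$ be a separable, unital, properly infinite C\*-algebra with any action of $\mathcal C$. Then taking the KK-class is a bijection onto $KK^{\mathcal C}(A,B)$ from the asymptotic unitary equivalence classes of equivariant representations of $A$ on full finitely generated projective $B$-modules. The classes mapping $[1_A]$ to $[1_B]$ correspond to the unital cocycle morphisms $A\to B$.*

Theorem A includes the Gabe–Szabó theorem for discrete groups. It also applies to inclusions, since a cocycle conjugacy matches the extensions of $A$ and $B$ defined by any Q-system in $\mathcal C$. For compact quantum groups, always taken reduced and second countable, it has the following consequences.

**Corollary C.** *Consider free actions of $\mathbb G$ on unital C\*-algebras whose fixed point algebra is a Kirchberg algebra with trivial relative commutant, and whose associated $\operatorname{Rep}\mathbb G$-action is amenable. Two such actions are conjugate if and only if there is a $KK^{\mathbb G}$-equivalence preserving $[1]\in K_0^{\mathbb G}$. Amenability is automatic if $\mathbb G$ is coamenable and of Kac type.*

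Call a representation *generating* if every irreducible representation occurs in one of its tensor powers.

**Theorem D.** *Let $U,V$ be generating unitary representations of an arbitrary $\mathbb G$, of finite dimension at least 2. Their quasi-free actions on Cuntz algebras are conjugate if and only if $1-[V]=a\,(1-[U])$ for an invertible element $a$ of the fusion ring $R(\mathbb G)$.*

**Corollary E.** *For $0<|q|<1$, the Temperley–Lieb–Jones category $\operatorname{Rep}SU_q(2)$ has exactly one outer amenable action on $\mathcal O_2$, up to cocycle conjugacy.*

**Method.** We show that the identity of $A$ factors approximately through $\mathcal C$ by inner maps (§3). This gives an averaging operator that turns arbitrary operators into approximate intertwiners. As a result, asymptotic commutants contain full properly infinite projections (§4). An index map then converts Kasparov cycles into such projections, and these into representations (§5). The proof needs no $\mathcal O_2$-embedding, $\mathcal O_\infty$-absorption or stable uniqueness theorem.

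## 2. Setting

### 2.1 Actions

We take $\mathcal C$ strict, with simple unit and countably many objects, and write $XY$ for $X\otimes Y$. Let $R_X:1\to\bar XX$ and $\bar R_X:1\to X\bar X$ be standard solutions of the conjugate equations, and let $d(X)=\|R_X\|^2$. Hilbert modules are countably generated.

An *action* on a separable C\*-algebra $A$ is a unitary tensor functor $\alpha$ from $\mathcal C$ to the nondegenerate $A$-$A$ correspondences. It is *outer* if it is fully faithful. In that case $\alpha(W)$ has no nonzero central vector for $W\in\operatorname{Irr}\mathcal C\setminus\{1\}$.

Let $A,B$ be unital, with actions $\alpha,\beta$. By rigidity, the modules $\alpha(X)$ and $\beta(X)$ are finitely generated projective. For a Hilbert $B$-module $E$ put $EX=E\otimes_B\beta(X)$, and likewise over $A$. If $x$ is a compact operator, so is $x\otimes1_X$. Put
$$A(X,Y)=\mathcal L(\alpha(X),\alpha(Y))\supset\operatorname{Hom}(X,Y).$$
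Thus $A(1,1)=A$ and $A(1,Y)=\alpha(Y)$. The letter $T$ always denotes an element of some $A(Y,Z)$.

For finitely generated projective $A$-modules $P,Q$, Frobenius reciprocity gives an isomorphism
$$\bigoplus_{W\in\operatorname{Irr}\mathcal C}\mathcal L(P,QW)\otimes\operatorname{Hom}(WY,Z)\cong\mathcal L(PY,QZ),\qquad S\otimes f\mapsto(1_Q\otimes f)(S\otimes1_Y).\tag{1}$$
Only finitely many summands are nonzero. Let $\mathbb E$ be the projection onto the summand $W=1$, which is $\mathcal L(P,Q)\otimes\operatorname{Hom}(Y,Z)$. It is continuous, is natural in $P,Q,Y,Z$, and commutes with tensoring by identities on the right. We write $\mathbb E_P$ when $Q=P$.

### 2.2 Representations and KK-theory

A *representation* of $A$ over $B$ is a Hilbert $B$-module $E$ with linear maps $\varphi:A(Y,Z)\to\mathcal L(EY,EZ)$ that preserve products and adjoints and satisfy
$$\varphi(f)=1_E\otimes f\quad(f\in\operatorname{Hom}(Y,Z)),\qquad\varphi(T\otimes1_X)=\varphi(T)\otimes1_X.$$
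These are the nondegenerate $\mathcal C$-Hilbert bimodules of [AKK], with structure maps $\alpha(X)\otimes_AE\to EX$ given by $T\otimes e\mapsto\varphi(T)e$.

A representation is *finite* if $E$ is finitely generated projective. A *unital cocycle morphism* is a representation with $E=B$. It is a *cocycle conjugacy* if all the maps $\varphi$ are bijective.

**Notation.** We omit $\varphi$ and identity tensor factors. For $x\in\mathcal L(E,E')$ and $T\in A(Y,Z)$, for example,
$$x^*Tx=(x\otimes1_Z)^*\varphi'(T)(x\otimes1_Y),\qquad[x,T]=(x\otimes1_Z)\varphi(T)-\varphi'(T)(x\otimes1_Y).$$
Every such $x$ commutes with the morphisms of $\mathcal C$.

Two finite representations are *asymptotically unitarily equivalent* if there is a norm-continuous path of unitaries $(v_t)_{t\ge0}$ between them with $\|[v_t,T]\|\to0$ for all $T$.

A *cycle* $(E_0,E_1,F)$ consists of two representations and an operator $F\in\mathcal L(E_0,E_1)$ that is unitary modulo compacts and has all $[F,T]$ compact. It is *degenerate* if $F$ is a unitary intertwiner. The group $KK^{\mathcal C}(A,B)$ consists of the homotopy classes of cycles, where a homotopy is a cycle over $B[0,1]=C([0,1],B)$. This is the definition of [AKK], after cutting by $1_A$. A finite representation $P$ gives the cycle $(P,0,0)$, and composition of morphisms corresponds to the Kasparov product.

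### 2.3 Amenability

The following definition is modelled on Exel's approximation property for Fell bundles [Ex].

**Definition 2.1.** An action on a unital algebra $A$ is *amenable* if, on every finite set of elements $T$, the identity can be approximated in norm by maps
$$\Psi(T)=w^*\,\mathbb E_P(u^*Tu)\,w.\tag{2}$$
Here $P$ is a finitely generated projective $A$-module, $X\in\mathcal C$, $u\in\mathcal L(PX,A)$ and $w\in\mathcal L(A,PX)$.

Amplifying $P,u,w$ and cutting by a projection shows that this property is Morita invariant among unital algebras. An action on a nonunital Kirchberg algebra is called amenable if the induced action on one, and hence every, nonzero unital corner is amenable.

By naturality of $\mathbb E$, we may replace $P$ by any larger module. In particular, we may take $P=A$ when $A$ is properly infinite.

**Proposition 2.2.** *Actions with the amplified QAP are amenable. Every action of an amenable category is amenable.*

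*Proof.* The amplified QAP is Morita invariant [GKN2, Theorem C], so we assume $A$ unital. Take simple objects $X_1,\dots,X_m$, with repetitions allowed, and put $d_i=d(X_i)$. Let $\xi\in\bigoplus_i\alpha(X_i\bar X_i)$. In (2) take
$$P=\bigoplus_i\alpha(X_i),\qquad X=\bigoplus_i\bar X_i,\qquad w=\xi,\qquad u^*=\bigoplus_id_i^{1/2}\bar R_{X_i}.$$
For $Y$ simple and $T\in A(1,Y)$, the $(j,i)$ entry of $u^*Tu$ is
$$(d_id_j)^{1/2}(\bar R_{X_j}\otimes1_Y\otimes\bar R_{X_i}^*)(T\otimes1_{X_i\bar X_i}).$$
Its decomposition (1) is obtained by decomposing $\bar X_jYX_i$ into simple objects. The trivial summands are given by the isometries $d_j^{-1/2}(1\otimes\gamma)R_{X_j}$, where $\gamma$ runs over an orthonormal basis of isometries $X_j\to YX_i$. Hence the $(j,i)$ entry of $\mathbb E_P(u^*Tu)$ is $c_{ji}(T\otimes1)$, where
$$c_{ji}=(d_i/d_j)^{1/2}\sum_\gamma\gamma^*\otimes\gamma^\vee,\qquad\gamma^\vee=(1\otimes\bar R_{X_i}^*)(1\otimes\gamma\otimes1)(R_{X_j}\otimes1):\bar X_i\to\bar X_jY.$$
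These are the entries of the canonical unitary half-braiding $c$ on $\bigoplus_{W\in\operatorname{Irr}\mathcal C}W\bar W$. So if the $X_i$ are distinct, then
$$\Psi(T)=(\xi\otimes1_Y)^*\,c_Y(T\otimes\xi).\tag{3}$$

Finite sums of maps (2) are again of the form (2). Indeed, given $(P_k,X'_k,u_k,w_k)$ for $k\in\mathbb Z/n$, take
$$P=\bigoplus_kP_k^{\oplus n},\qquad X=\bigoplus_kX'_k.$$
On the $l$-th copy of $P_kX'_k$, let $u$ have component $u_k$ and let $w$ have component $n^{-1}w_k$, and set their other components to zero. This produces the sum of all mixed terms $w_{k'}^*\mathbb E(u_{k'}^*Tu_k)w_k$. To separate the diagonal terms from the mixed ones, we use the following convention, which is part of Definition 2.1:

> **Finite sums of maps of the form (2) are allowed as approximating maps.**

Only this convention, and no closure property of the single maps (2), is used below. The remarks after Definition 2.1 apply to each summand.

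The amplified QAP [GKN2, Definition B] gives a net of finite sums of maps (3) converging to the identity on $A(1,Y)$ for every simple $Y$. Since these maps commute with morphisms of $\mathcal C$ and with tensoring by identities, (1) gives convergence for all $T$.

For the second statement, take $\xi=\bigoplus_i\lambda_id_i^{-1/2}\bar R_{X_i}$ with $\lambda_i\ge0$. The partial trace of $\gamma\gamma^*$ over $X_i$ is $d_j/d(Y)$, so (3) becomes
$$\Psi(T)=d(Y)^{-1}\sum_{i,j}\lambda_i\lambda_j\dim\operatorname{Hom}(X_j,YX_i)\;T.$$
Amenability of $\mathcal C$ [HI] gives finitely supported unit vectors $\lambda$ for which these scalars tend to 1 for every $Y$. ∎

### 2.4 Classical results used

- **(K)** If $A$ is a unital Kirchberg algebra, every unital completely positive (ucp) map $A\to A$ is a pointwise norm limit of maps $a\mapsto s^*as$ with $s\in A$ an isometry [KP, Proposition 1.4].
- **(Z)** Simple purely infinite C\*-algebras have real rank zero (Zhang; see [Rø, §4.1]).
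- **(C)** If a C\*-algebra contains a full properly infinite projection, then every $K_0$-class is represented by such a projection, uniquely up to Murray–von Neumann equivalence (Cuntz; see [Rø, Proposition 4.1.4]).
- **(H)** The Fredholm modules over $C[0,1]$ given by evaluation at 0 and at 1 are related by unitary equivalence, addition of degenerate modules, and operator homotopy (Kasparov; see [Bl, Theorem 18.5.3]).

## 3. Inner factorization through the category

In §§3–5, $A$ and $B$ are as in Theorem B.

For automorphisms and finite index endomorphisms, the next lemma follows from results of Kishimoto and Izumi; see [Iz]. We give a direct proof for all correspondences.

**Lemma 3.1.** *Let $\mathcal X$ be a nondegenerate $A$-$A$ correspondence with no nonzero central vector. For every $S\in\mathcal X$ we have $\inf_s\|s^*Ss\|=0$, where $s$ runs over the isometries of $A$.*

*Proof.* Call the infimum $\lambda(S)$, and put $\eta(S)=(\|S\|^2-\lambda(S)^2)^{1/2}$. We use that every nonzero hereditary subalgebra of $A$ contains the range projection of an isometry.

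Fix an isometry $s$ and let $y=\langle s^*Ss,s^*Ss\rangle$. For every isometry $t$,
$$\|t^*yt\|\ge\|t^*s^*Sst\|^2\ge\lambda(S)^2.$$
We can choose $t$ with $t^*yt$ close to the least spectral value of $y$, so $y\ge\lambda(S)^2$. Therefore
$$\|(1-ss^*)Ss\|^2=\|s^*\langle S,S\rangle s-y\|\le\eta(S)^2.$$
If $p$ is a projection and $ss^*\le p$, it follows that $\|(1-p)Ss\|\le\eta(S)$. Taking the supremum over such $s$ gives $\|(1-p)Sp\|\le\eta(S)$. The same holds for $1-p$, so $\|pS-Sp\|\le2\eta(S)$. By (Z), positive contractions lie in the closed convex hull of the projections. Hence
$$\|aS-Sa\|\le8\eta(S)\|a\|\qquad(a\in A).\tag{4}$$

Since $\lambda(s^*Ss)\ge\lambda(S)$, we can choose isometries $s_n$ so that $S_0=S$ and $S_{n+1}=s_n^*S_ns_n$ satisfy $\eta(S_n)\le2^{-n}$ for $n\ge1$. By (4),
$$\|S_{n+1}-S_n\|=\|s_n^*(S_ns_n-s_nS_n)\|\le8\cdot2^{-n}.$$
Thus $S_n$ converges. Its limit is central by (4), and is therefore zero. ∎

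Fix a state $\rho$ on $A$ and put
$$\omega=(\rho\otimes\mathrm{id})\circ\mathbb E_A:A(Y,Z)\to\operatorname{Hom}(Y,Z).$$

**Lemma 3.2.** *There are isometries $s_n\in A$ with $s_n^*Ts_n\to\omega(T)$ for all $T$.*

*Proof.* By separability and (1), it suffices to treat finitely many $S_i\in A(1,W_i)$ with $W_i$ simple. By (K), choose an isometry $s$ with $s^*S_is\approx\rho(S_i)$ whenever $W_i=1$. Apply Lemma 3.1 to the vector $(s^*S_is)_i$ in $\bigoplus_{W_i\ne1}\alpha(W_i)$ to obtain an isometry $s'$. Then $ss'$ gives the required approximation. ∎

In particular, $\omega$ is unital and positive on each $A(X,X)$. It commutes with morphisms of $\mathcal C$ and with tensoring by identities.

**Proposition 3.3.** *Let $\mathfrak F$ be a finite set of elements $T$, and let $\varepsilon>0$. There are $X\in\mathcal C$, $u\in A(X,1)$ and $w\in A(1,X)$ such that each $T\in\mathfrak F\cap A(Y,Z)$ admits $f_T\in\operatorname{Hom}(XY,XZ)$ with*
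$$\|w\|^2\,\|u^*Tu-f_T\|<\varepsilon,\qquad\|w^*f_Tw-T\|<\varepsilon.\tag{5}$$

*Proof.* By amenability, approximate the identity on $\mathfrak F$ by
$$\Psi(T)=\sum_{l=1}^mw_l^*\,\mathbb E_A(u_l^*Tu_l)\,w_l,\qquad u_l\in A(X_l,1),\quad w_l\in A(1,X_l).$$
The elements $\mathbb E_A(u_l^*Tu_{l'})$, for $T\in\mathfrak F$ and all $l,l'$, have their $A$-coefficients in a finite set $\Omega\subset A$.

By nuclearity, choose ucp maps $\theta:A\to M_k$ and $\sigma:M_k\to A$ with $\sigma\theta\approx\mathrm{id}$ on $\Omega$. The matrix $(\sigma(e_{ij}))$ is positive and $A$ is properly infinite, so $\sigma(e_{ij})=b_i^*b_j$ for some $b_i\in A$.

Choose isometries $t_{li}\in A$ with orthogonal ranges, for $l\le m$ and $i\le k$. Apply (K) to
$$a\mapsto\sum_{l,i,j}\theta(a)_{ij}\,t_{li}t_{lj}^*+\rho(a)\Big(1-\sum_{l,i}t_{li}t_{li}^*\Big).$$
With $s$ the resulting isometry, the elements $c_{li}=st_{li}$ satisfy
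$$c_{li}^*ac_{l'j}\approx\delta_{ll'}\theta(a)_{ij}\qquad(a\in\Omega),$$
with arbitrarily small error.

Put $X=\bigoplus_{l,i}X_l$. Let $u'$ be the row $(u_lc_{li})$ and $w$ the column $(b_iw_l)$. Then
$$w^*\omega(u'^*Tu')w=\sum_{l,l',i,j}w_l^*b_i^*\,\omega(c_{li}^*u_l^*Tu_{l'}c_{l'j})\,b_jw_{l'}\approx\sum_lw_l^*(\sigma\theta\otimes\mathrm{id})\big(\mathbb E_A(u_l^*Tu_l)\big)w_l\approx T.$$
So $f_T=\omega(u'^*Tu')$ satisfies the second inequality of (5) if the approximations are good enough. By Lemma 3.2, $u=u's_n$ satisfies the first for large $n$. ∎

For representations $E',E$ define the **averaging operator**
$$\Lambda(z)=\varphi_E(u)(z\otimes1_X)\varphi_{E'}(w),\qquad z\in\mathcal L(E',E).$$
Since $z$ commutes with $f_T$, (5) gives, for contractions $z,z'$ and $T\in\mathfrak F$,
$$\|\Lambda(z)^*T\Lambda(z')-w^*f_T\,z^*z'\,w\|<\varepsilon.\tag{6}$$

A *unit vector* in a Hilbert $B$-module is a vector $\xi$ with $\langle\xi,\xi\rangle=1_B$. We also regard it as an isometry from $B$.

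**Lemma 3.4.** *Some representation of $A$ over $B$ has a unit vector.*

*Proof.* For $Y\in\mathcal C$, let $E_Y$ be the separated completion of the algebraic sum $\bigoplus_XA(X,Y)\otimes\beta(X)$ for the inner product
$$\langle a\otimes b,a'\otimes b'\rangle=\langle b,\omega(a^*a')b'\rangle.$$
In $E_Y$ we have $af\otimes b=a\otimes fb$ for morphisms $f$ of $\mathcal C$. Positivity follows from that of $\omega$, since direct sums in $\mathcal C$ combine a finite sum into one elementary tensor.

The map $(a\otimes b)\otimes c\mapsto(a\otimes1_Z)\otimes(b\otimes c)$ is an isometry $E_YZ\to E_{YZ}$. It is onto, because every element of $A(X,YZ)$ has the form $(a\otimes1_Z)(1_X\otimes R_Z)$ with $a\in A(X\bar Z,Y)$. These unitaries are associative and identify $E_Y$ with $E_1Y$.

Left composition by $T$ now defines a representation on $E_1$, and $1\otimes1$ is a unit vector. ∎

## 4. Asymptotic commutants

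For representations $E',E$, let $M(E',E)$ be the space of bounded norm-continuous paths $x:[0,\infty)\to\mathcal L(E',E)$ with $\|[x_t,T]\|\to0$ for all $T$, modulo paths tending to zero. Let $I(E',E)$ consist of the classes of compact-valued paths. Then $M(E)=M(E,E)$ is a unital C\*-algebra, and $I(E)=I(E,E)$ is a closed ideal. These are equivariant versions of the localization algebras of [DWW].

We shall use the following observation.

$(*)$ *If $x$ is a bounded continuous path in $\mathcal L(E',E)$, $k\in M(E')$, and $x_t^*Tx_t-k_tT\to0$ for all $T$, then $x\in M(E',E)$ and $x^*x=k$.*

Indeed, expand $[x_t,T]^*[x_t,T]$. Its four terms are asymptotic to $\pm k_tT^*T$, and they cancel. The same holds for sequences.

Fix increasing finite sets $\mathfrak F_n\ni1_A$ whose union is dense in every $A(Y,Z)$. Let $u_n,w_n,\Lambda_n$ be given by Proposition 3.3 for $(\mathfrak F_n,1/n)$.

**Lemma 4.1.** *There are bounded continuous paths $s_0(t),s_1(t)$ in $A$ with $s_i(t)^*s_j(t)\to\delta_{ij}$ and $[s_i(t),T]\to0$ for all $T$.*

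*Proof.* Take isometries $r_0,\dots,r_3\in A$ with orthogonal ranges. Put $a_i^n=\Lambda_n(r_i)$, using the identity representation of $A$. By (5) and (6), $(a_i^n)^*Ta_j^n\to\delta_{ij}T$. By $(*)$, $[a_i^n,T]\to0$.

Pass to a subsequence so that $[(a_i^{n+1})^*,a_2^n]\to0$. For $i=0,1$ put $b_i^n=a_2^na_{i+2}^{n+1}$. Then, for $i,j\in\{0,1\}$,
$$(b_j^n)^*b_i^n\to\delta_{ij},\qquad(a_j^n)^*b_i^n\to0,\qquad(a_j^{n+1})^*b_i^n\to0.$$
Join $a_i^n$ to $b_i^n$ by the path $\cos\theta\,a_i^n+\sin\theta\,b_i^n$, and join $b_i^n$ to $a_i^{n+1}$ in the same way. ∎

Call a positive contraction $h\in I(E)$ **large** if there is a continuous path of unit vectors $\xi_t\in E$ with $h_t\xi_t-\xi_t\to0$.

**Proposition 4.2.** *Let $h\in I(E)$ be large, and let $k\in I(E')$ be a positive contraction. There is $x\in I(E',E)$ with $x^*x=k$ and $hx=x$.*

*Proof.* Represent $h$ and $k$ by paths of compact positive contractions. For $j\ge0$ put $J_j=[j-1,j+1]\cap[0,\infty)$. Choose $n=n(j)\to\infty$ so slowly that
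$$\sup_{t\in J_j}\big(\|[h_t,u_n]\|+\|u_n\|\,\|h_t\xi_t-\xi_t\|\big)\|w_n\|\longrightarrow0.\tag{7}$$

The algebra $\mathcal K(E')$ has an approximate unit of elements $y^*y$ with $y\in\mathcal K(E',B^m)$ contractive. Since $B$ is properly infinite, we may take $m=1$. The set $\{w_nk_t^{1/2}:t\in J_j\}$ is a norm-compact set of compact operators. So we can choose a contraction $y_j\in\mathcal K(E',B)$ with
$$\|w_n\|\,\|f_T\|\,\|(1-y_j^*y_j)w_nk_t^{1/2}\|<1/n\qquad(t\in J_j,\ T\in\mathfrak F_n).$$

For $t\in J_j$ put $x_t^j=\Lambda_n(\xi_ty_j)k_t^{1/2}$. This is a continuous path of compact operators. By (5) and (6),
$$\|(x_t^j)^*Tx_t^j-k_t^{1/2}Tk_t^{1/2}\|<3/n\qquad(T\in\mathfrak F_n).$$
Taking $T=1$ gives a uniform bound on the $x_t^j$. Using (7) as well, we obtain, for all $T$ and uniformly for $t\in J_j$ as $j\to\infty$,
$$(x_t^j)^*Tx_t^j-k_tT\to0,\qquad h_tx_t^j-x_t^j\to0.$$

It remains to glue these paths. The convergence $[h_t,a]\to0$ is uniform on compact subsets of $A$. We can therefore slow down the paths of Lemma 4.1 so that $[h_t,s_i(t)]\to0$. Choose continuous functions $c_j\ge0$ that vanish outside $(j-1,j+1)$ and satisfy $\sum_jc_j^2=1$. Set
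$$x_t=\sum_jc_j(t)\,s_{j\bmod2}(t)\,x_t^j.$$
At each time at most two terms are nonzero, and they have opposite parity. The cross terms in $x_t^*Tx_t$ therefore tend to zero. Thus $x_t^*Tx_t-k_tT\to0$ and $h_tx_t-x_t\to0$. Now apply $(*)$. ∎

Every representation $E$ has a continuous path of compact positive contractions $e_t$ such that
$$e_t\to1\ \text{strictly},\qquad[e_t,T]\to0\ \text{for all }T.\tag{8}$$
This is Arveson's convexity argument. For a sequential approximate unit, the commutators with $T$ are bounded, compact and strictly null, hence weakly null. Take convex combinations and interpolate linearly.

**Proposition 4.3.** *If $E$ has a unit vector, then every class in $K_0(I(E))$ is represented by a large projection. Two large projections with the same class are equivalent.*

*Proof.* We first construct a large projection, using the scaling element trick of Blackadar and Cuntz [BC]. Choose functions $f,g\in C_0(0,1]$ with values in $[0,1]$ such that $g(1)=1$ and $fg=g$. With $e\in I(E)$ as in (8), the element $g(e)$ is large.

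Apply Proposition 4.2 with $E'=E\oplus E$ and $k=f(e)\oplus f(e)$. We get $x_1,x_2\in I(E)$ with
$$x_i^*x_j=\delta_{ij}f(e),\qquad g(e)x_i=x_i.$$
Then $f(e)x_i=x_i$, so $v=x_1+(1-f(e))^{1/2}$ is an isometry in $1+I(E)$, and $v^*x_2=0$. Hence $p=1-vv^*$ is a projection in $I(E)$ with $px_2=x_2$. For a unit vector $\xi$ we have $\langle x_{2,t}\xi,x_{2,t}\xi\rangle\to1$. Normalizing these vectors for large $t$ shows that $p$ is large.

Every large projection $q$ is full by Proposition 4.2. It is properly infinite by the same proposition with $k=q\oplus q$. Conversely, a full properly infinite projection contains a copy of $p$, and so is large. Now apply (C). ∎

## 5. Proof of Theorem B

### 5.1 The index

An adjointable isometric intertwiner $E\to E'$ induces a map $K_0(I(E))\to K_0(I(E'))$. This map is independent of the intertwiner, since two choices differ by a partial isometry in $M(E')$. Define
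$$\mathsf K(B)=\varinjlim_EK_0(I(E)).$$

Put
$$Q(E)=\{x\in\mathcal L(E):[x,T]\text{ is compact for all }T\}/\mathcal K(E).$$
Every such $x$ has an asymptotically commuting path of compact perturbations, for instance $x(1-e_t)$. Two bounded continuous paths with this property differ by an element of $I(E)$. We obtain a canonical unital homomorphism $Q(E)\to M(E)/I(E)$, and hence a boundary map
$$\partial:K_1(Q(E))\to K_0(I(E)).$$

Let $\mathsf x=(E_0,E_1,F)$ be a cycle. Choose a representation $D$ and a unitary intertwiner $J:E_1\oplus D\to E_0\oplus D$; for example, take $D=(E_0\oplus E_1)^\infty$. Define
$$\operatorname{Ind}\mathsf x=\partial[J(F\oplus1_D)]\in\mathsf K(B).$$
This is independent of $J$, because unitary intertwiners lift to unitaries of $M(E_0\oplus D)$. It is unchanged on enlarging $D$, so it is also independent of $D$.

The index is additive and vanishes on degenerate cycles. It is invariant under unitary equivalence and operator homotopy. It commutes with the evaluation maps $B[0,1]\to B$. For a finite representation $P$, the operator attached to $(P,0,0)$ is the backward shift on $P^\infty$. Therefore
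$$\operatorname{Ind}(P,0,0)=[1_P]=-\operatorname{Ind}(0,P,0).$$

**Lemma 5.1.** *If $\operatorname{Ind}\mathsf x=0$, then $[\mathsf x]=0$ in $KK^{\mathcal C}(A,B)$.*

*Proof.* After adding a degenerate cycle, we may assume that $\mathsf x=(E,E,F)$ and that $\partial[F]=0$ in $K_0(I(E))$. By exactness, after adding finitely many copies of $(E,E,1)$, the image of $F$ lifts to a unitary of $M(E)$. Thus there is a bounded continuous path $F_t\in F+\mathcal K(E)$ with
$$F_t^*F_t-1\to0,\qquad F_tF_t^*-1\to0,\qquad[F_t,T]\to0.$$
On two copies of $C_0([0,\infty),E)$, this path defines a cycle over $C([0,\infty],B)$. Its fibre at 0 is a compact perturbation of $\mathsf x$, and its fibre at $\infty$ is zero. ∎

### 5.2 From projections to representations

The next lemma adapts Phillips's reparametrization argument [Ph, §1.3].

**Lemma 5.2.** *Let $p\in I(E)$ be a projection. Suppose that $p$ is equivalent to $p\circ r$ for every continuous $r:[0,\infty)\to[0,\infty)$ tending to infinity. Then $p$ is equivalent in $I(E\oplus P)$ to $1_P$ for some finite representation $P$.*

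*Proof.* Represent $p$ by a continuous path of compact projections.

*Claim.* Let $\mathfrak F$ be finite and $\varepsilon>0$. For all sufficiently large $a$ and all $b\ge a$, there is a continuous path $(v_t)_{t\in[a,b]}$ in $\mathcal K(E)$ with
$$v_a=p_a,\qquad v_t^*v_t=p_a,\qquad v_tv_t^*=p_t,\qquad\|[v_t,T]\|<\varepsilon\quad(T\in\mathfrak F).$$

If not, there are disjoint intervals $[a_n,b_n]$ tending to infinity on which no such path exists. Choose $r$ equal to $a_n$ on $[a_n,b_n]$. Take $y\in I(E)$ with $y^*y=p\circ r$ and $yy^*=p$. By polar decomposition, we may assume that $y_t^*y_t=p_{r(t)}$ and $y_ty_t^*=p_t$ for large $t$. Then $v_t=y_ty_{a_n}^*$ is a path as required for large $n$. This contradiction proves the claim.

Now choose $a_n\uparrow\infty$ so that the claim gives a path $v^n$ on $[a_n,a_{n+1}]$ for $(\mathfrak F_n,2^{-n})$. The module $P=p_{a_1}E$ is finitely generated projective. Define a continuous path of isometries $V_t:P\to E$, with range projections $p_t$, by
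$$V_t=v_t^nv_{a_n}^{n-1}\cdots v_{a_2}^1\qquad(t\in[a_n,a_{n+1}]).$$
For such $t$ and $T\in\mathfrak F_n$,
$$\|V_t^*TV_t-V_{a_n}^*TV_{a_n}\|\le2^{-n}.$$
So $\theta(T)=\lim_tV_t^*TV_t$ exists for all $T$. It is multiplicative because $[p_t,T]\to0$. The other axioms of a representation hold at each time $t$. By $(*)$, $V\in I(P,E)$, and $V$ is the required equivalence. ∎

**Proposition 5.3.** *For every cycle $\mathsf x$ there is a finite representation $P$ with a unit vector such that $\operatorname{Ind}\mathsf x=[1_P]$. Moreover, $[\mathsf x]=[P]$ in $KK^{\mathcal C}(A,B)$.*

*Proof.* By Lemma 3.4, we may add a degenerate cycle and assume that $\mathsf x=(E,E,F)$, where $E$ has a unit vector. By Proposition 4.3, $\partial[F]=[p]$ for a large projection $p$.

Reparametrization by $r$ is an endomorphism of $M(E)$. It preserves $I(E)$ and fixes the image of $Q(E)$ in the quotient. Naturality of $\partial$ gives $[p\circ r]=[p]$. Since $p\circ r$ is large, it is equivalent to $p$.

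Lemma 5.2 now gives $P$, which has a unit vector because $p$ is large. Finally, apply Lemma 5.1 to $\mathsf x\oplus(0,P,0)$. ∎

### 5.3 Homotopy invariance

**Proposition 5.4.** *Homotopic cycles have the same index.*

*Proof.* The algebra $B[0,1]$ also satisfies the hypotheses of Theorem B. By Proposition 5.3, the index of a homotopy is $[1_P]$ for some finite representation $(P,\theta)$ over $B[0,1]$. So it suffices to prove that the endpoint fibres satisfy $[1_{P_0}]=[1_{P_1}]$ in $\mathsf K(B)$.

As a Hilbert module, $P\cong C[0,1]\otimes P_0$. Thus
$$\theta(T)\in C[0,1]\otimes\mathcal K(P_0Y,P_0Z).$$
A unital representation $\pi$ of $C[0,1]$ on a separable Hilbert space $H$ gives the representation $(\pi\otimes\mathrm{id})\theta$ of $A$ on $H\otimes P_0$. A Fredholm module $(H_0,H_1,F)$ over $C[0,1]$, cut by the unit, therefore gives a cycle
$$(H_0\otimes P_0,\ H_1\otimes P_0,\ F\otimes1).$$
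The compactness conditions hold because $1_{P_0}$ is compact.

This construction preserves sums, unitary equivalence, degeneracy and operator homotopy. It sends evaluation at $i$ to $(P_i,0,0)$. By (H), these two cycles have the same index. ∎

### 5.4 Conclusion

A finite representation $P$ is full if and only if it has a unit vector. Indeed, if $P$ is full, then $B$ is a summand of some $P^n$. Also $P^n$ is a summand of $P$, because $A$ acts unitally on $P$.

Asymptotically unitarily equivalent finite representations have the same index, so they have the same KK-class by Lemma 5.1. The map in Theorem B is therefore well defined. It is surjective by Proposition 5.3.

Suppose that full finite representations $P,P'$ have the same KK-class. By Proposition 5.4, $[1_P]=[1_{P'}]$ in $K_0(I(P\oplus P'\oplus D))$ for some $D$. Both projections are large, so they are equivalent by Proposition 4.3. This gives a unitary in $I(P,P')$. By polar decomposition it lifts to a continuous path of unitaries. This proves injectivity.

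Finally, suppose that the class of $P$ maps $[1_A]$ to $[1_B]$. Then $P$ and $B$ are given by full properly infinite projections with the same $K_0$-class. By (C), $P\cong B$ as Hilbert modules, so the representation is a unital cocycle morphism. ∎

## 6. Proof of Theorem A

**(1)** We use a one-sided Elliott intertwining; compare [Sz] for groups. By Theorem B, $x$ and $x^{-1}$ are induced by unital cocycle morphisms $\varphi:A\to B$ and $\psi:B\to A$. The same theorem gives continuous unitary paths $u_t\in A$ and $v_t\in B$ with
$$\operatorname{Ad}u_t\circ\psi\varphi\to\mathrm{id},\qquad\operatorname{Ad}v_t\circ\varphi\psi\to\mathrm{id}$$
pointwise on all $A(Y,Z)$ and $B(Y,Z)$. Put $c_t=v_t\varphi(u_t)^*$. Since $\operatorname{Ad}u_t^*(T)\to\psi\varphi(T)$ and $\operatorname{Ad}v_t^*(S)\to\varphi\psi(S)$, we have
$$\operatorname{Ad}c_t(\varphi(T))\to\varphi(T),\qquad\operatorname{dist}\big(\operatorname{Ad}c_t^*(S),\varphi(A(Y,Z))\big)\to0\tag{9}$$
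for all $T\in A(Y,Z)$ and $S\in B(Y,Z)$.

Choose increasing finite sets $\mathfrak F_n$ and $\mathfrak G_n$ with dense unions in all $A(Y,Z)$ and $B(Y,Z)$, respectively. Put $z_0=1$, and suppose that the unitary $z_{n-1}\in B$ has been chosen. Pick $a$ so large that
$$\|\operatorname{Ad}(c_a^*c_t)(\varphi(T))-\varphi(T)\|<2^{-n}\qquad(t\ge a,\ T\in\mathfrak F_n).$$
Apply (9) to the elements $\operatorname{Ad}(c_az_{n-1}^*)(S)$. We find $b>a$ such that $z_n=z_{n-1}c_a^*c_b$ satisfies
$$\|S-\operatorname{Ad}z_n(\varphi(T_{S,n}))\|<2^{-n}\qquad(S\in\mathfrak G_n)$$
for suitable elements $T_{S,n}$. Add these elements to every $\mathfrak F_m$ with $m>n$.

Concatenate the paths $z_{n-1}c_a^*c_t$, $t\in[a,b]$. Along the resulting path, the conjugates of $\varphi$ converge pointwise to a unital cocycle morphism $\Phi$. It is asymptotically unitarily equivalent to $\varphi$, so it has class $x$.

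The morphism $\Phi$ is isometric because the nonzero algebras $A(X,X)$ are simple. It has dense range because $\|S-\Phi(T_{S,n})\|\le2^{1-n}$. Hence it is a cocycle conjugacy.

**(2)** Passing to corners, we may assume that $A$ and $B$ are unital. Choose a nonzero projection $q\in B$ representing the image of $[1_A]$, and apply (1) to $A$ and $qBq$. This gives an equivariant Morita equivalence of class $x$.

If the original algebras are stable, the imprimitivity bimodule is isomorphic to $B$ as a Hilbert module [BGR]. It is then a cocycle conjugacy. ∎

## 7. Compact quantum groups

We use right actions $\delta:\mathcal A\to\mathcal A\otimes C(\mathbb G)$ with $\delta$ injective, and take $\mathcal C=\operatorname{Rep}\mathbb G$ with the reversed tensor product.

Tannaka–Krein duality [Ne, SW] identifies conjugacy classes of free actions on unital algebras $\mathcal A$ with cocycle conjugacy classes of $\mathcal C$-actions on unital algebras $A$. Here $A=\mathcal A^{\mathbb G}$, and
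$$A(X,Y)\subset\mathcal L(H_X,H_Y)\otimes\mathcal A$$
is the space of equivariant $\mathcal A$-module maps $H_X\otimes\mathcal A\to H_Y\otimes\mathcal A$. Under this correspondence $KK^{\mathbb G}$ is $KK^{\mathcal C}$ [AKK], and $K_0^{\mathbb G}(\mathcal A)=K_0(A)$.

*Proof of Corollary C.* A central vector in $A(1,W)$ has its coordinates in $A'\cap\mathcal A=\mathbb C$. It therefore lies in $\operatorname{Hom}(1,W)$. By Frobenius reciprocity the $\mathcal C$-action is outer, and Theorem A applies. If $\mathbb G$ is coamenable and of Kac type, then $\mathcal C$ is amenable [NT, §2.7], and Proposition 2.2 applies. ∎

*Proof of Corollary E.* Existence follows from [GKN2, Corollary G] and Proposition 2.2. Let $\mathcal A$ be the free action of $\mathbb G=SU_q(2)$ corresponding to a $\mathcal C$-action on $\mathcal O_2$. Its crossed product is Morita equivalent to $\mathcal O_2$. By the Green–Julg theorem, $KK^{\mathbb G}(D,\mathcal A)=0$ whenever $D$ has the trivial action.

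Voigt proved that the trivial actions generate $KK^{\mathbb G}$ as a localizing subcategory [Vo]. Hence $\mathcal A$ is a zero object. The zero class is thus a unit-preserving equivalence between any two of the actions in question, and Theorem A applies. ∎

### Quasi-free actions

Let $U$ be a generating representation on $H=\mathbb C^d$, with $d\ge2$. Its quasi-free action on $\mathcal O_d$ is given by $\delta(S_i)=\sum_jS_j\otimes U_{ji}$. We identify $H^{\otimes n}$ with the span $H^n$ of the words $S_\mu$ of length $n$. Every irreducible representation is realized on a Hilbert space of isometries, so the action is free, as in [Ga, §7].

**Proposition 7.1.** *The algebra $A=\mathcal O_d^{\mathbb G}$ is a Kirchberg algebra, $A'\cap\mathcal O_d=\mathbb C$, and the $\mathcal C$-action on $A$ is amenable.*

*Proof.* Let $\Sigma$ be the set of invariant unit vectors in the spaces $H^n$, $n\ge1$. It is a semigroup of isometries in $A$. Since $U$ is generating, for every nonzero representation $Y$ some $H_Y\otimes H^k$ contains an invariant unit vector.

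In particular, there is $a_0\in\Sigma$, say in $H^m$. There is also $a_1\in\Sigma$ lying in some $(H^m\ominus\mathbb Ca_0)\otimes H^k$. Then $a=a_0a_1$ and $b=a_1a_0$ are orthogonal vectors of the same length $L$.

Fix $j\ge1$ and put $s=a^jb^j$. We claim that the map $\xi\mapsto s^*\xi s$ on $H^j$ has norm less than 1. Otherwise $\xi\otimes s=s\otimes\xi'$ for some unit vectors $\xi,\xi'\in H^j$. Comparing tensor factors one at a time shows that $s$ is a multiple of $\xi^{\otimes2L}$. This is impossible, since its halves $a^j$ and $b^j$ are orthogonal.

Now take finitely many monomials $S_\mu S_\nu^*$. Compression by a long element of $\Sigma$ turns those of degree zero into scalars. It turns each of the others into an element of some $H^j$ or $(H^j)^*$. Further compressions preserve these spaces, and by the claim they can make the latter elements arbitrarily small. A diagonal argument gives $s_n\in\Sigma$ and a state $\omega$ with
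$$s_n^*xs_n\to\omega(x)1\qquad(x\in\mathcal O_d).\tag{10}$$
The state $\omega$ is invariant under $\mathbb G$ and under the gauge action. By (10), $A'\cap\mathcal O_d=\mathbb C$. Applied entrywise, $\omega$ maps $A(Y,Z)$ to $\operatorname{Hom}(Y,Z)$.

Let $X=\bigoplus_{N\le n<2N}U^{\otimes n}$. Let $u\in A(X,1)$ be the multiplication map $\xi\otimes x\mapsto\xi x$, and put $w=N^{-1/2}u^*$. The map $T\mapsto w^*\omega(u^*Tu)w$ is given entrywise by the ucp map
$$\Phi_N(x)=\frac1N\sum_{N\le|\mu|,|\nu|<2N}\omega(S_\mu^*xS_\nu)\,S_\mu S_\nu^*.$$
If $x$ is a monomial of degree $j$ and $N$ is large, only terms with $|\mu|-|\nu|=j$ contribute, and in these $S_\mu^*xS_\nu$ is a scalar. So $\Phi_N(x)=(1-|j|/N)x$, and $\Phi_N\to\mathrm{id}$ pointwise.

On $A$, the map $\Phi_N$ factors through $\operatorname{End}(X)$, so $A$ is nuclear. By (10), $\mathbb E_A(s_n^*u^*Tus_n)\to\omega(u^*Tu)$, so the action is amenable.

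Finally, let $0\ne x\in A_+$. For large $N$ we have $\omega(u^*xu)\ne0$. Choose a simple object $Y$ and an isometry $g\in\operatorname{Hom}(Y,X)$ with $g^*\omega(u^*xu)g=c>0$. An invariant unit vector in $H_Y\otimes H^k$ is an isometry $v\in A(1,Y)$. The elements $y_n=us_ngv\in A$ satisfy $y_n^*xy_n\to c1$. Since $A\ne\mathbb C$, it is simple and purely infinite. ∎

*Proof of Theorem D.* By Proposition 7.1 and Corollary C, it remains to decide when a unit-preserving $KK^{\mathbb G}$-equivalence exists. We follow Gabe's computation for compact groups [Gb].

Let $\mathcal T$ be the Toeplitz algebra on $\mathcal F=\bigoplus_{n\ge0}H^{\otimes n}=\mathbb C\Omega\oplus\mathcal F_+$, generated by the creation operators $\ell_\xi$. The extension
$$0\to\mathcal K(\mathcal F)\to\mathcal T\to\mathcal O_d\to0$$
has the ucp splitting $x\mapsto(\omega(S_\mu^*xS_\nu))_{\mu,\nu}$. Indeed, this map sends each monomial to a finite rank perturbation of the corresponding Toeplitz monomial. It is equivariant because $\omega$ is invariant.

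The projection $\mathcal F\to\mathcal F_+$, with creation operators acting on both spaces, defines a class $\kappa\in KK^{\mathbb G}(\mathcal T,\mathbb C)$. It is inverse to the unit map $\mathbb C\to\mathcal T$. One composite is clearly 1. For the other, use Pimsner's homotopy [Pi] on $\mathcal F\otimes\mathcal T$. Keep the creation operators on $\mathcal F_+\otimes\mathcal T$ fixed, and let $\ell_\xi$ act on the remaining summand by
$$\Omega\otimes y\mapsto\cos\theta\ \Omega\otimes\ell_\xi y+\sin\theta\ \xi\otimes y.$$
For each $\theta$ this is an equivariant isometry $H\otimes\mathcal F\otimes\mathcal T\to\mathcal F\otimes\mathcal T$, so it defines an equivariant representation of $\mathcal T$. At $\theta=\pi/2$ we obtain the composite. At $\theta=0$ we obtain the identity plus a degenerate cycle.

The vacuum projection gives a $KK^{\mathbb G}$-equivalence $\mathbb C\to\mathcal K(\mathcal F)$. The class $\kappa$ sends this projection to $1-[U]\in R(\mathbb G)=KK^{\mathbb G}(\mathbb C,\mathbb C)$. Equivariantly semisplit extensions give exact triangles in $KK^{\mathbb G}$ [NV]. Hence there is an exact triangle
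$$C_0(\mathbb R)\otimes\mathcal O_d\longrightarrow\mathbb C\xrightarrow{\,1-[U]\,}\mathbb C\xrightarrow{\ \text{unit}\ }\mathcal O_d,$$
and a similar one for $V$.

Map the triangle for $V$ to the triangle for $U$, using the identity on the second copy of $\mathbb C$. By the triangle axioms and the five lemma, a compatible equivalence of the Cuntz algebras exists if and only if a compatible equivalence of the first copies of $\mathbb C$ exists. The former is a unit-preserving $KK^{\mathbb G}$-equivalence. The latter is an invertible $a\in R(\mathbb G)$ with $1-[V]=a(1-[U])$. ∎

Thus conjugacy of these actions is decided by the fusion rules alone. For $\mathbb G=SU_q(N)$, the fusion ring is a polynomial ring over $\mathbb Z$, so $a=\pm1$, and dimensions force $a=1$. In this case the conjugacy class of the action determines $U$.
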